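\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\usepackage{cite}

\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bc}{\mathbf c}
\newcommand{\bv}{\mathbf v}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
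\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\title{Stable bands, cross seas, and the first-order flocking transition in kinetic alignment models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider kinetic models of Vicsek type whose spatially homogeneous dynamics has a second-order phase transition.
We prove that, for weak alignment and in large periodic boxes of any dimension $n\ge2$, the full model has a first-order transition with hysteresis.
On both sides of the critical density there is a nonlinearly stable travelling band, in which an ordered liquid coexists with a disordered gas.
We compute the coexisting densities and prove the lever rule.
The band is stable when the liquid fills less than $16/25$ of the box, and unstable when it fills more.
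In dimension two we construct stable crossing bands, which persist at higher densities.
In the whole space we construct the domain walls between the two phases and determine their speed.
\end{abstract}

\section{Introduction}

This paper concerns the order of the transition to collective motion.
Vicsek et al.~\cite{vicsek} reported a continuous transition.
Gr\'egoire and Chat\'e~\cite{gregoire} found that it is discontinuous in large systems, because the particles gather in dense bands which travel through a disordered gas.
Degond, Frouvelle and Liu~\cite{DFL} solved the spatially homogeneous kinetic version of the problem.
There the order of the transition can be read from the ratio of the alignment rate to the noise, and the usual saturating alignment laws give a second-order transition.
They left open how ordered and disordered regions are joined in space, and how the walls between them move.

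We show that spatial dependence changes the order of the transition.
We take the model of~\cite{DFL} with any smooth law for which this ratio is $\eps(|J|-b|J|^3+\dots)$, where $J$ is the local current, $b>0$ and $\eps$ is small.
The homogeneous theory then predicts a second-order transition at the density $\rho_c=n/\eps$, with critical exponent $\frac12$.
Write the mean density as
\[
\rho=(1-\theta)\rho_{\rm gas}+\theta\rho_{\rm liq},\qquad
\rho_{\rm gas}=\rho_c-\frac{2\eps}{9b},\quad \rho_{\rm liq}=\rho_c+\frac{4\eps}{9b},
\]
so that $\rho_c$ corresponds to $\theta=\frac13$. We obtain the following picture.
\begin{itemize}
\item[(i)] For $0<\theta<1$, a large periodic box carries a travelling band.
To leading order, it is a slab of ordered liquid of density $\rho_{\rm liq}$ which fills a fraction $\theta$ of the box, surrounded by a gas of density $\rho_{\rm gas}$.
\item[(ii)] The band is nonlinearly stable for $\theta<\frac{16}{25}$, against all small perturbations in dimension~$n$.
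The uniform state is stable for $\theta<\frac13$.
For $\theta>\frac13$, both the uniform state and the homogeneous flock are unstable.
So there is an interval of bistability below $\rho_c$, and the mean current jumps when the system passes from the uniform state to the band.
\item[(iii)] For $\theta>\frac{16}{25}$ the band is destabilized by oblique sound waves.
In dimension two, for almost every shape of the box, two bands crossing at a right angle form a stable travelling wave for $0<\theta<\frac{35}{24}$.
\item[(iv)] In the whole space there are planar domain walls between uniform and von Mises--Fisher equilibria, with a speed that is explicit at leading order.
\end{itemize}
The thresholds do not depend on the alignment law or on the interaction kernel, and those in (ii) do not depend on the dimension or on the shape of the box.
The central result is the stability statement of Theorem~\ref{thm-band}.
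It says that every solution $h$ which starts near the band $H$, with the same mass, is global and satisfies
\[
\|h(t)-H(\cdot-\bv t-y_\infty)\|\le C\|h(0)-H\|\,e^{-\lambda t}
\]
for some shift $y_\infty$, with constants which are uniform in $\eps$ after rescaling.
To our knowledge, no spatially inhomogeneous state of a kinetic Vicsek-type model had been proved to be stable.

The results are asymptotic.
The box has sides of order $\ell/\eps$ mean free paths, where $\ell$ is any sufficiently large number and $\eps$ is small depending on $\ell$.
We do not prove stability in the limit of infinite volume at fixed $\eps$, and we do not classify all attractors.

The liquid--gas description of flocking comes from the physics literature~\cite{solontailleur,solonchate}.
Travelling solutions of hydrodynamic closures were studied in~\cite{bertin,caussin,solon}, by reduction to a Newton equation.
In particular~\cite{solon} contains explicit $\tanh$ fronts and a numerical study of stability in one dimension.
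The profile equations below are of the same type.
Bands were computed at the kinetic level in~\cite{ihle,griette}, and formal bifurcation equations were derived in~\cite{trenado}.
Crossing bands were identified in simulations, under the name of cross sea, by K\"ursten and Ihle~\cite{kursten}.
At high density, the recent simulations of~\cite{duan} show wide bands obeying the lever rule, and cross seas whose angle tends to a right angle.
This agrees qualitatively with (i) and (iii).
They also indicate that many patterns disappear in the limit of infinite size.

The rigorous stability results that we know of concern homogeneous states.
The kinetic model was introduced in~\cite{degondmotsch} and derived from particles in~\cite{bolley}, and its homogeneous dynamics is described in~\cite{frouvelleliu,DFL}.
For an alignment rate proportional to $|J|$, Bouin and Frouvelle~\cite{bouin} proved the stability of the uniform state below the critical density.
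Stability slightly beyond the threshold was obtained in~\cite{merino} for a BGK model and in~\cite{guhe} for a Fokker--Planck model, in regimes of fast particles or, equivalently, of small boxes.
For the Toner--Tu equations we refer to~\cite{choi}.

Our starting point is that, near $\rho_c$, sound waves are much faster than alignment.
Averaging over them gives a parabolic system in which a band is a steady state of a nonlocal Allen--Cahn equation, and whose spectrum can be located completely.
Several of the tools are classical: the spectral expansion of~\cite{ellis}, the compensating functions of~\cite{kawashima}, the filtering method of~\cite{schochet}, and the treatment of interface eigenvalues in~\cite{nishiura}.
The stabilization of an interface by a conserved mass is known from~\cite{rubinstein,mori}.

Section~\ref{sec-model} presents the model and states the results.
Section~\ref{sec-average} derives the averaged system and shows that its stable patterns give stable travelling waves of the kinetic equation.
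Section~\ref{sec-patterns} constructs bands and cross seas and determines their stability.
Section~\ref{sec-walls} deals with domain walls, and section~\ref{sec-conclusion} concludes.
Appendix~\ref{sec-linear} contains the proof of the linear estimates.

\section{Kinetic model and main results}
\label{sec-model}

\subsection{The model and its homogeneous equilibria}

Let $n\ge2$, and let $\Sp$ be the unit sphere of $\R^n$ with its uniform probability measure.
The density $f(t,x,\omega)$ of particles with position $x$ and direction $\omega\in\Sp$ solves
\begin{equation}
\label{kinetic}
\partial_tf+\omega\cdot\nabla_xf+\eps\,\nu(|\mathcal J_f|)\,\nabla_\omega\cdot\Big(P_{\omega^\perp}\frac{\mathcal J_f}{|\mathcal J_f|}\,f\Big)=\tau(|\mathcal J_f|)\,\Delta_\omega f,
\end{equation}
where $\mathcal J_f=K*J_f$, $J_f=\int_\Sp\omega f\,\dd\omega$, and $P_{\omega^\perp}$ is the projection orthogonal to $\omega$.
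This is the model of~\cite{DFL}, in units where the speed and the noise $\tau(0)$ are equal to~$1$.
The parameter $\eps>0$ measures the strength of the alignment.

\begin{hypothesis}~
\label{hyp}
\begin{enumerate}
\item[(i)] The kernel $K$ is a rotation invariant probability measure on $\R^n$, and the moment $K_2=\frac1{2n}\int|x|^2\,\dd K$ is finite. The local interaction $K=\delta_0$ is allowed.
\item[(ii)] We have $\nu(|J|)=|J|\,g(|J|^2)$ and $\tau(|J|)=\vartheta(|J|^2)$, where $g$ and $\vartheta$ are smooth and positive, $g(0)=\vartheta(0)=1$, and $b:=\vartheta'(0)-g'(0)>0$.
\end{enumerate}
\end{hypothesis}

An example is $\nu(|J|)=|J|/\sqrt{1+|J|^2}$ and $\tau=1$.
Up to a change of units, this is the regularized Vicsek model considered at the end of~\cite[Section 5.4]{DFL}, with noise $1/\eps$.

We recall the following from~\cite[Sections 2.4 and 4.2]{DFL}.
The homogeneous equilibria are the constants and the von Mises--Fisher distributions $\rho M_{\kappa\Omega}$.
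Here $M_{\kappa\Omega}$ is the probability density proportional to $e^{\kappa\,\omega\cdot\Omega}$, and $\kappa=\eps\nu(|J|)/\tau(|J|)$, where $J$ is the current of $\rho M_{\kappa\Omega}$.
For small $J\neq0$ this condition reads
\begin{equation}
\label{branch}
\rho=\rho_c\Big[1+\Big(b+\frac{\eps^2}{n(n+2)}\Big)|J|^2+O(|J|^4)\Big],\qquad\rho_c=\frac n\eps.
\end{equation}
We call the equilibria of this branch \emph{flocks}.
In the example above, every homogeneous solution converges to the uniform state if $\rho\le\rho_c$, and every homogeneous solution with nonzero current converges to a flock if $\rho>\rho_c$.

\subsection{Scalings}

We introduce the constants
\[
d=\frac{n-1}{n^2(n+2)}+(n-1)K_2,\qquad A=\frac2{3b\sqrt n},\qquad\gamma=(n-1)bA^2,
\]
the small parameter $\eta=\eps\sqrt{\gamma/d}$ and the large parameter $\Lambda=(\sqrt n\,d\,\eta)^{-1}$. We set
\begin{equation}
\label{scaling}
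f(t,x,\omega)=\rho_c+\frac{2\eps}{3b}\,h(d\eta^2t,\eta x,\omega).
\end{equation}
The speed $\Lambda$ in the new variables is the sound speed $1/\sqrt n$ in the original ones.

Let $\Pi_j$ be the projector on spherical harmonics of degree $j$, let $\Pi=\Pi_0+\Pi_1$, and let $h_\perp=h-\Pi h$.
We write $\Pi h=q+\sqrt n\,\omega\cdot u$ and identify $\Pi h$ isometrically with the pair $(q,u)$.
Then $\mathcal J_f=\eps A\tilde u$, where $\tilde u=K_\eta*u$ and $K_\eta$ is the image of $K$ under $x\mapsto\eta x$.
Equation~\eqref{kinetic} becomes
\begin{equation}
\label{rescaled}
\partial_th=\mathcal A_\eps h+N_\eps(h).
\end{equation}
The operator $\mathcal A_\eps$ acts on the Fourier mode $e^{ik\cdot x}$ as $(d\eta^2)^{-1}B(\eta k)$, where
\[
B(\xi)=\cL-(n-1)(1-\hat K(\xi))\Pi_1-i\,\omega\cdot\xi,\qquad\cL=\Delta_\omega+(n-1)\Pi_1.
\]
The operator $\cL$ vanishes on the range of $\Pi$ and is at most $-2n$ on its orthogonal complement.
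The nonlinear term is
\begin{equation}
\label{def-N}
N_\eps(h)=\frac1\gamma\Big[\frac{\vartheta-1}{\eps^2}\,\Delta_\omega h+(n-1)\frac{g-1}{\eps^2}\sqrt n\,\omega\cdot\tilde u-Ag\,\nabla_\omega\cdot(hP_{\omega^\perp}\tilde u)\Big],
\end{equation}
with $g$ and $\vartheta$ evaluated at $\eps^2A^2|\tilde u|^2$.
Its coefficients are smooth functions of $(\eps,\tilde u)$ up to $\eps=0$, and they vanish for $\tilde u=0$.
We define $N_0$ by letting $\eps=0$ and $\tilde u=u$.
Since $\int_\Sp P_{\omega^\perp}\dd\omega=\frac{n-1}n\mathrm I$, the restriction of $\Pi N_0$ to the range of $\Pi$ is
\begin{equation}
\label{def-cN}
\cN(q,u)=\big(0,(\tfrac32q-|u|^2)\,u\big).
\end{equation}

Except in Theorem~\ref{thm-walls}, we work on the torus $\T=\prod_i\R/\ell_i\mathbb Z$, with $\ell_i=\ell a_i$.
The shape $(a_1,\dots,a_n)$ is fixed.
We denote averages over $\T$ by $\av\cdot$.
The \emph{mean} $\av q$ of $h$ is conserved, and we write
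\[
\av q=\theta-\tfrac13,
\]
in agreement with the introduction.
We fix an integer $s>\frac n2$ and denote by $\|\cdot\|_s$ the norm of $X^s=H^s(\T;L^2(\Sp))$.

\subsection{Main results}

\begin{definition}
\label{def-stable}
A travelling wave is a solution of~\eqref{rescaled} of the form $H(x-\bv t,\omega)$.
It is \emph{stable} if there are $\delta_0,C,\lambda>0$ with the following property.
If $h_0$ has the same mean as $H$ and $\|h_0-H\|_s\le\delta_0$, then the solution $h$ starting from $h_0$ is global, and there is $y_\infty\in\R^n$ such that
\[
\|h(t)-H(\cdot-\bv t-y_\infty)\|_s\le C\|h_0-H\|_s\,e^{-\lambda t}\quad\text{for all }t\ge0.
\]
It is \emph{unstable} if solutions with the same mean, starting arbitrarily close to $H$, reach a fixed positive distance from the set of translates of $H$.
For a flock, this set is replaced by the set of all flocks with the same density.
\end{definition}

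We say that a statement holds \emph{in large boxes}, for $\theta$ in an open interval, if the following is true.
For every compact subinterval $I$ and every tolerance $\delta>0$ there is $\ell_0$, and for every $\ell\ge\ell_0$ there is $\eps_0>0$, such that the statement holds for all $\theta\in I$ and $0<\eps\le\eps_0$.
The constants of stability may depend on $\ell$ and $I$, but not on $\eps$ or $\theta$.

All profiles are built from the function
\[
\psi(x)=\frac1{1+e^{x/\sqrt2}}.
\]

\begin{theorem}
\label{thm-band}
Assume Hypothesis~\ref{hyp}. In large boxes of any shape, the following holds.
\begin{itemize}
\item[(i)] For $0<\theta<1$ there is a travelling wave $H(x_1,\omega)$, called the band, with $|\bv-\Lambda e_1|\le\delta$ and
\[
\sup_{|x_1|\le\ell_1/2}\big\|H(x_1,\cdot)+\tfrac13-(1+\sqrt n\,\omega_1)\,\psi(|x_1|-z_1)\big\|_{L^2(\Sp)}\le\delta,
\]
for some $z_1$ such that $|2z_1/\ell_1-\theta|\le\delta$.
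\item[(ii)] The band is stable for $0<\theta<\frac{16}{25}$ and unstable for $\frac{16}{25}<\theta<1$.
\item[(iii)] The uniform state is stable for $\theta<\frac13$. The uniform state and the flocks are unstable for $\theta>\frac13$.
\end{itemize}
\end{theorem}

\begin{remark}
The mean current of the band is $\av{J_f}=\eps A(\theta e_1+O(\delta))$.
It does not vanish at $\rho_c$, where it is one third of the current in the liquid.
For $0<\theta<\frac13$, an open set of initial data converges to the uniform state and another open set converges to a band.
This is hysteresis in the sense of~\cite[Section 4.3]{DFL}.
It occurs at densities where, in the example above, all homogeneous solutions become disordered.
\end{remark}

\begin{theorem}
\label{thm-cross}
Assume Hypothesis~\ref{hyp}. Let $n=2$ and let $a_1/a_2$ be transcendental.
In large boxes, for $0<\theta<\frac{35}{24}$, there is a stable travelling wave with $|\bv-\Lambda(e_1+e_2)|\le\delta$ and
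\[
\sup_{|x_i|\le\ell_i/2}\Big\|H(x,\cdot)+\tfrac13+\tfrac\theta5-\sum_{i=1}^2(1+\sqrt2\,\omega_i)\,\psi(|x_i|-z_i)\Big\|_{L^2(\Sp)}\le\delta,
\]
for some $z_1,z_2$ such that $|2z_i/\ell_i-\frac35\theta|\le\delta$.
\end{theorem}

The last result is set in $\R^n$.
It gives the speed of a wall as a function of the density of the gas next to it.

\begin{theorem}
\label{thm-walls}
Assume Hypothesis~\ref{hyp}, and let $y$ range over a compact subinterval of $(\frac34,\frac32)$.
For $\eps$ small and for each sign there is a travelling wave $H^\pm_y(x_1,\omega)$ with velocity
\[
\bv=\Big(\Lambda\pm\frac3{2\sqrt2}(y-1)\Big)e_1,
\]
which converges to a uniform state of density less than $\rho_c$ as $x_1\to\pm\infty$, and to a flock as $x_1\to\mp\infty$.
As $\eps\to0$, in $L^2(\Sp)$ and uniformly in $x_1$ and $y$,
\[
H^\pm_y\to\tfrac23y^2-y+(1+\sqrt n\,\omega_1)\,y\,\psi(\pm yx_1).
\]
There is $y_\eps\to1$ such that $H^+_{y_\eps}$ and $H^-_{2-y_\eps}$ have the same velocity and exactly the same end states.
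The densities of these states are $\rho_{\rm gas}+o(\eps)$ and $\rho_{\rm liq}+o(\eps)$.
\end{theorem}

\begin{remark}
All these waves give positive densities $f$. Indeed, a profile solves
\[
\vartheta\,\Delta_\omega H=\eta(\omega-d\eta\bv)\cdot\nabla_xH-(n-1)g\sqrt n\,\omega\cdot\tilde u+\eps^2Ag\,\nabla_\omega\cdot(HP_{\omega^\perp}\tilde u).
\]
By elliptic regularity on $\Sp$, each derivative in $x$ can be traded for a derivative in $\omega$, uniformly in $\eps$.
Our constructions control $n$ more derivatives in $x$ than is needed for boundedness in $x$.
So $H$ is bounded uniformly in $\eps$, and $f=\rho_c+O(\eps)$.
\end{remark}

\section{Averaging and stability of travelling waves}
\label{sec-average}

In this section the torus is fixed and $\eps\to0$.
We reduce the existence and the stability of travelling waves to a spectral problem which does not contain $\eps$.

\subsection{Local analysis about the critical equilibrium}

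The range of $\Pi$ is spanned by the constant $(1,0)$ and by two families of modes, where $k$ belongs to the dual lattice:
\[
\begin{array}{lll}
\text{acoustic modes:}&\tfrac1{\sqrt2}(1,e)\,e^{ik\cdot x},&k\ne0,\ e=\pm k/|k|,\\[3pt]
\text{shear modes:}&(0,e')\,e^{ik\cdot x},&e'\cdot k=0,\ |e'|=1.
\end{array}
\]
We call $e$ and $e'$ the polarizations.
Let $U(t)$ multiply an acoustic mode by $e^{-it\,k\cdot e}$ and fix the other modes.
Let $\cD$ multiply an acoustic mode by $-\frac12|k|^2$ and a shear mode by $-d'|k|^2$, where $d'=d^{-1}\big(\frac1{2n(n+2)}+(n-1)K_2\big)$, and let $\cD(1,0)=0$.
The semigroup $e^{t\cD}$ is analytic and compact.

Let $Y^\pm=H^s(\T;H^{\pm1}(\Sp))$. On a time interval $[0,T]$ we use the norm
\[
\tn h=\|h\|_{L^\infty X^s}+\eta^{-1}\|h_\perp\|_{L^2Y^+}.
\]
The next lemma is proved in appendix~\ref{sec-linear}.

\begin{lemma}~
\label{lem-linear}
\begin{itemize}
\item[(i)] The semigroup $e^{t\mathcal A_\eps}$ is a contraction on $X^s$.
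For each $t>0$, the difference $e^{t\mathcal A_\eps}-U(\Lambda t)e^{t\cD}\Pi$ tends to $0$ in operator norm as $\eps\to0$.
Applied to a fixed element of the range of $\Pi$, it tends to $0$ uniformly for bounded $t\ge0$.
\item[(ii)] If $\partial_th=\mathcal A_\eps h+G$ then, with $C$ independent of $\eps$ and $T$,
\[
\tn h\le C\big(\|h(0)\|_s+\|\Pi G\|_{L^1X^s}+\eta\|G_\perp\|_{L^2Y^-}\big).
\]
\end{itemize}
\end{lemma}

The space $H^s(\T)$ is an algebra, and $\Pi N_\eps(h)$ involves only moments of $h$.
So $\Pi N_\eps$ is smooth on $X^s$, and its derivatives are bounded on bounded sets, uniformly in $\eps$.
For $\|h\|_s,\|h'\|_s\le R$, formula~\eqref{def-N} also gives
\[
\|N_\eps(h)-N_\eps(h')\|_{Y^-}\le C_R\big(\|h-h'\|_{Y^+}+\|h'\|_{Y^+}\|h-h'\|_s\big).
\]
By Lemma~\ref{lem-linear}(ii), for $T\le1$ the Duhamel map is smooth and has Lipschitz constant $O(T+\eta)$ on any fixed ball for $\tn\cdot$.
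Hence, for $\|h_0\|_s\le R$ and $\eps$ small, equation~\eqref{rescaled} has a unique solution, continuous in $X^s$, on an interval $[0,T_R]$ independent of $\eps$.
It depends smoothly on $h_0$.
The solution and its first derivative with respect to $h_0$ are bounded for $\tn\cdot$, uniformly in $\eps$.
In the Duhamel formula for either of them, the part of the source orthogonal to the range of $\Pi$ contributes $O(\eta)$.

\subsection{The averaged model}

We write $h^y=h(\cdot+y)$.
Given $\bc\in\R^n$, we use the frame moving with velocity $\Lambda\bc$, and set
\[
\Phi^th_0=h(t)^{\Lambda t\bc},\qquad W(t)V=(U(t)V)^{t\bc}.
\]
The unitary group $W(t)$ multiplies each mode by $e^{-it\mu}$, where the \emph{frequency} $\mu$ is
\begin{equation}
\label{frequency}
\mu=k\cdot e-k\cdot\bc\quad\text{(acoustic modes)},\qquad\mu=-k\cdot\bc\quad\text{(shear modes)}.
\end{equation}
Constants have frequency $0$.
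Let $E_\mu$ be the orthogonal projector on the modes of frequency $\mu$.

\begin{definition}
A \emph{pattern} with velocity $\bc$ is a smooth real pair $V=(q,u)$ such that
\[
E_0V=V,\qquad\cD V+E_0\cN(V)=0.
\]
Its linearized operator is
\[
\cM=\cD+\sum_\mu E_\mu\,\cN'(V)\,E_\mu.
\]
The pattern is \emph{spectrally stable} if, on pairs of mean zero, all nonzero eigenvalues of $\cM$ have negative real part and the generalized kernel of $\cM$ is spanned by $\partial_1V,\dots,\partial_nV$.
\end{definition}

The sum in $\cM$ is bounded on every Sobolev space.
So $e^{t\cM}$ is a compact analytic semigroup, and the spectrum of $\cM$ consists of eigenvalues which do not depend on the Sobolev index.
Moreover $\cM$ commutes with $W(t)$, and $\cM\,\partial_iV=0$.

\begin{proposition}
\label{prop-average}
Let $V$ be a pattern and $T>0$.
For $(\eps,h_0)$ close to $(0,V)$ in $\R_+\times X^s$, the solution exists on $[0,T]$ and $D\Phi^t(h_0)$ is uniformly bounded there.
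As $(\eps,h_0)\to(0,V)$,
\begin{gather}
\label{av-1}\sup_{0\le t\le T}\|\Phi^th_0-V\|_s\to0,\\
\label{av-2}\|D\Phi^T(h_0)-W(\Lambda T)e^{T\cM}\Pi\|_{X^s\to X^s}\to0.
\end{gather}
\end{proposition}

\begin{proof}
Let $S(t)$ be the linear semigroup in the moving frame, and $R=\|V\|_s+1$.
For $t\le T_R$, the Duhamel formula gives
\[
\Phi^th_0=S(t)V+\int_0^tS(t')\cN(V)\,\dd t'+O\Big(\int_0^t\|\Phi^{t'}h_0-V\|_s\,\dd t'\Big)+o(1).
\]
By Lemma~\ref{lem-linear}(i) we may replace $S(t)$ by $W(\Lambda t)e^{t\cD}$.
By the Riemann--Lebesgue lemma, applied mode by mode, the sum of the first two terms converges uniformly to
\[
e^{t\cD}V+\int_0^te^{t'\cD}E_0\cN(V)\,\dd t'=V.
\]
Gr\"onwall's lemma gives~\eqref{av-1} on $[0,T_R]$.
Finitely many repetitions give~\eqref{av-1} and the bound on $D\Phi^t$ on $[0,T]$.

For~\eqref{av-2}, take sequences $\eps_j\to0$, $h_{0,j}\to V$ and $\|w_{0,j}\|_s\le1$.
We may assume that $\Pi w_{0,j}$ converges weakly to some $w_0$.
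Let $w_j(t)=D\Phi^t(h_{0,j})w_{0,j}$.
The source $G_j(t)=\Pi N'_{\eps_j}(\Phi^th_{0,j})w_j(t)$ is bounded in $L^\infty X^s$. Define
\[
v_j(t)=e^{t\cD}w_0+\int_0^te^{(t-t')\cD}\,W(-\Lambda_jt')\,G_j(t')\,\dd t'.
\]
Lemma~\ref{lem-linear}, dominated convergence and the compactness of $e^{t\cD}$ show that
\[
w_j(t)-W(\Lambda_jt)v_j(t)\to0\quad\text{for each }t>0.
\]
The integral term in $v_j$ is bounded in $C^{1/4}([0,T];H^{s+1})$, by parabolic smoothing.
So a subsequence of $v_j$ converges in $C([0,T];H^s)$ to some $v$.

The orbit of $v(t)$ under $W$ is precompact, so convolution with $K_\eta$ tends to the identity uniformly on it.
Hence $G_j(t)-\cN'(V)W(\Lambda_jt)v(t)\to0$ for each $t>0$, and this difference is bounded.
We approximate $v$ by finitely many modes and apply the Riemann--Lebesgue lemma again.
This shows that $W(-\Lambda_jt)G_j(t)$ converges weakly in $L^2(0,T;H^s)$ to $\sum_\mu E_\mu\cN'(V)E_\mu v(t)$.
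Therefore $v(t)=e^{t\cM}w_0$.
Finally $e^{T\cM}\Pi w_{0,j}\to e^{T\cM}w_0$ by compactness, which proves~\eqref{av-2}.
\end{proof}

\subsection{Stability and rate of convergence}

\begin{proposition}
\label{prop-persist}
Let $V$ be a spectrally stable pattern with mean $\bar q$.
For $(\eps,\bar q')$ close to $(0,\bar q)$, equation~\eqref{rescaled} has a stable travelling wave $H$ with mean $\bar q'$, and its constants of stability are independent of $(\eps,\bar q')$.
As $(\eps,\bar q')\to(0,\bar q)$, we have $\|H-V\|_{s+n}\to0$ and $\bv-\Lambda\bc\to0$.
Every translation which fixes $V$ fixes $H$.
\end{proposition}

The idea is that the time-$T$ map is a contraction modulo translations.
This gives existence and stability at once.
We need two norms, because differentiating a translation costs a derivative.

\begin{proof}
Let $\dist_r(h,h')=\min_y\|h-(h')^y\|_r$, for $r\in\{s,s+n\}$.
By spectral stability there is $T$ such that, for both values of $r$, every pair $w$ of mean zero satisfies
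\begin{equation}
\label{split}
e^{T\cM}w=y\cdot\nabla V+w',\qquad|y|\le C\|w\|_r,\qquad\|w'\|_r\le\tfrac14\|w\|_r.
\end{equation}

\emph{Step 1: contraction.}
We claim that there is $\delta_1>0$ such that, for $\eps$ small,
\begin{equation}
\label{contraction}
\dist_r(\Phi^Th,\Phi^Th')\le\tfrac12\dist_r(h,h')
\end{equation}
whenever $h$ and $h'$ have the same mean, $\dist_r(h,V)\le\delta_1$ and $\dist_{r+2}(h',V)\le\delta_1$.
After translating $h$ and $h'$, we may assume that $\|h'-V\|_{r+2}\le\delta_1$ and that $\alpha:=\|h-h'\|_r=\dist_r(h,h')\le2\delta_1$.
We apply~\eqref{av-2} in $X^r$ along the segment from $h'$ to $h$, and~\eqref{split} with $w=\Pi(h-h')$.
Since $W$ fixes $\nabla V$, we get, as $(\eps,\delta_1)\to0$,
\[
\Phi^Th-\Phi^Th'=y\cdot\nabla V+W(\Lambda T)w'+o(\alpha)\quad\text{in }X^r.
\]
By~\eqref{av-1} in $X^{r+2}$ and Taylor's formula,
\[
(\Phi^Th')^y-\Phi^Th'=y\cdot\nabla V+o(\alpha)\quad\text{in }X^r.
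\]
Subtracting the two identities proves~\eqref{contraction}.

\emph{Step 2: the wave.}
From now on $\delta_1$ is fixed, and $o(1)$ refers to $(\eps,\bar q')\to(0,\bar q)$.
Let $V'=V+\bar q'-\bar q$, and let $\mathcal B$ be the set of $h$ with mean $\bar q'$ and $\dist_{s+n}(h,V)\le\delta_1$.
For $h\in\mathcal B$, estimate~\eqref{contraction} with $h'=V'$ and~\eqref{av-1} give
\begin{equation}
\label{invariant}
\dist_{s+n}(\Phi^Th,V)\le\tfrac12\dist_{s+n}(h,V)+o(1).
\end{equation}
So $\Phi^T$ maps $\mathcal B$ into itself.
The set $\mathcal B$ is closed in $X^s$, by weak compactness.
Its quotient by translations is therefore complete for $\dist_s$, and $\Phi^T$ is a contraction on it because $s+n\ge s+2$.
Let $H$ represent the unique fixed point.
By~\eqref{invariant} we can choose $H$ with $\|H-V\|_{s+n}=o(1)$.
It is a limit of translates of $\Phi^{jT}V'$, so it is fixed by the translations which fix $V$.

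For $0\le t\le T$, the function $\Phi^tH$ belongs to $\mathcal B$ by~\eqref{av-1}, and it also represents a fixed point.
Hence it is a translate of $H$.
The translates of $H$ form a torus, on which $\Phi^t$ acts continuously and commutes with translations.
It is thus a one-parameter subgroup of this torus, that is, $\Phi^tH=H^{-t\sigma}$ for some $\sigma\in\R^n$.
So $H$ is a travelling wave with $\bv=\Lambda\bc+\sigma$.
We may take $\sigma$ orthogonal to $\{y:y\cdot\nabla V=0\}$.
On this orthogonal complement, $y\mapsto V^y$ is injective near $0$.
Since $V^{-t\sigma}\to V$ uniformly on $[0,T]$ by~\eqref{av-1}, we conclude that $\sigma\to0$.

\emph{Step 3: convergence.}
Let $h_0$ have mean $\bar q'$, with $\alpha:=\|h_0-H\|_s\le\delta_1/2$.
By~\eqref{contraction} and induction, there are $y_j$ such that $\|\Phi^{jT}h_0-\Phi^{jT}H^{y_j}\|_s\le2^{-j}\alpha$.
The bound on $D\Phi^t$ gives
\[
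\|\Phi^th_0-\Phi^tH^{y_j}\|_s\le C2^{-j}\alpha\quad\text{for }jT\le t\le(j+1)T.
\]
Since $\Phi^t$ acts on the translates of $H$ by a translation, it follows that $\|H^{y_{j+1}}-H^{y_j}\|_s\le C2^{-j}\alpha$.
So $H^{y_j}$ converges geometrically to a translate of $H$.
This is stability, with $\lambda=(\ln2)/T$.
\end{proof}

\begin{remark}
\label{rem-planar}
The same proof works in the invariant subspace of functions of $(x_1,\omega)$.
So a pattern $V(x_1)$ gives a travelling wave as soon as it is spectrally stable in this subspace.
\end{remark}

\begin{proposition}
\label{prop-unstable}
Let $V$ be a pattern for which $\cM$ has an eigenvalue with positive real part.
A travelling wave $H\in X^{s+2}$ is unstable if $\eps$, $\|H-V\|_s$ and $|\bv-\Lambda\bc|$ are small enough.
\end{proposition}

\begin{proof}
Let $\sigma=\bv-\Lambda\bc$ and $\Psi(h)=(\Phi^Th)^{T\sigma}$.
Let $\mathcal O$ be the set of translates of $H$, or the set of flocks with the same density if $H$ is a flock.
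It is a compact $C^1$ manifold of fixed points of $\Psi$.
We restrict $L=D\Psi(H)$ to functions of mean zero.
By~\eqref{av-2} and the compactness of $e^{T\cM}$, the operator $L$ is close in norm to $L_0=W(\Lambda T)e^{T\cM}\Pi$.

Choose $r_0>1$ which is smaller than the spectral radius of $e^{T\cM}$ and is not the modulus of one of its eigenvalues.
The isometry $W(\Lambda T)$ commutes with $e^{T\cM}$.
Neumann series on the two spectral subspaces therefore bound the resolvent of $L_0$ on the circle of radius $r_0$, uniformly in $\eps$.
It follows that the spectrum of $L$ outside this circle is a nonempty finite set of eigenvalues.

We conclude as in~\cite{henry}.
Let $L\varphi=z\varphi$ with $r=|z|$ maximal, where $\varphi$ is real if $z$ is real.
We have $\|L^j\|\le Cr^{3j/2}$, and $\Psi$ is of class $C^2$.
Induction on $j$ gives
\[
\Psi^j(H+\alpha\re\varphi)=H+\alpha\re(z^j\varphi)+O(\alpha^2r^{2j})
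\]
as long as $\alpha r^j\le\delta_2$, for a small $\delta_2$ independent of $\alpha$.
The span of $\re\varphi$ and $\operatorname{Im}\varphi$ meets the tangent space of $\mathcal O$ only at $0$, because $L$ is the identity on the latter.
At the last admissible $j$, the distance to $\mathcal O$ is therefore at least $c\,\delta_2$, however small $\alpha$ is.
\end{proof}

\section{Bands and cross seas}
\label{sec-patterns}

We now construct patterns made of $p=1$ or $p=2$ orthogonal bands, and locate the spectrum of $\cM$.
We set
\[
\bc=\sum_{i\le p}e_i,\qquad\phi=\frac{3\theta}{2p+1}.
\]
In this section $o(1)$ refers to $\ell\to\infty$, uniformly for $\phi$ in a compact subset of $(0,1)$.

\subsection{The profiles}

Let $\cZ$ be the space of pairs
\[
\Big(\sum_{i\le p}(v_i(x_i)-\av{v_i}),\ \sum_{i\le p}v_i(x_i)\,e_i\Big).
\]
It is spanned by the constants $(0,e_i)$ and by the acoustic modes with polarization $e_i$, for $i\le p$.
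All of them have frequency $0$.
On $\cZ$, the operator $\cD$ is $v_i\mapsto\frac12v_i''$.
The projection of a pair $(0,G)$ on $\cZ$ is found by equating $2v_i-\av{v_i}$ with the average of $G_i$ over the variables other than $x_i$.

We look for $V$ in $(\theta-\frac13,0)+\cZ$, with components $u_i$.
If $p=1$, then $\cN(V)$ depends only on $x_1$ and is directed along $e_1$, so $E_0\cN(V)$ is its projection on $\cZ$.
If $p=2$, we assume that $n=2$ and that $a_1/a_2$ is irrational.
Then $\cZ$ and $(1,0)$ span the range of $E_0$, and the same conclusion holds.
With $F(u)=u(u-\frac12)(1-u)$, the pattern equation becomes
\begin{equation}
\label{profile}
u_i''+F(u_i)+w_iu_i=0,\qquad w_i=\tfrac32(\theta-\av{u_i})-\sum_{j\ne i}\av{u_j^2}.
\end{equation}
Note that $\psi''+F(\psi)=0$.

\begin{lemma}
\label{lem-profile}
For $\ell$ large, system~\eqref{profile} has a solution such that $u_i$ is positive, even and $\ell_i$-periodic, with $u_i'<0$ on $(0,\ell_i/2)$.
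The numbers $w_i$, $u_i''(0)$ and $u_i''(\ell_i/2)$ are $O(e^{-c\ell})$, and there are $z_i$ such that
\begin{equation}
\label{mesa}
\frac{2z_i}{\ell_i}=\phi+o(1),\qquad\sup_{|x|\le\ell_i/2}|u_i(x)-\psi(|x|-z_i)|=o(1).
\end{equation}
\end{lemma}

\begin{proof}
For fixed $w$, the equation $u''+F(u)+wu=0$ has the first integral
\[
\tfrac12(u')^2=G_w(u)-E,\qquad G_w(u)=\tfrac14u^2(1-u)^2-\tfrac w2u^2.
\]
For small $w$, the function $G_w$ has minima at $0$ and at a point $u_w$ near $1$.
At both points $G_w''=\frac12+O(w)$, and $G_w(u_w)=-\frac w2+O(w^2)$.
For $(\alpha_i,\beta_i)$ near $(1-\phi,\phi)$, we define $E_i$ and $w_i$ by
\[
E_i=e^{-\alpha_i\ell_i/\sqrt2},\qquad E_i-G_{w_i}(u_{w_i})=e^{-\beta_i\ell_i/\sqrt2}.
\]
The corresponding orbit between the two minima is periodic, and its turning points are exponentially close to them.
We evaluate $2\int\dd u/\sqrt{2(G_{w_i}(u)-E_i)}$ near each minimum.
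In one period, the orbit spends a length $\alpha_i\ell_i+O(1)$ below $\frac12$ and a length $\beta_i\ell_i+O(1)$ above $\frac12$.
The integrals of $u$ and of $u^2$ over one period are $\beta_i\ell_i+O(1)$.

The requirement that the period be $\ell_i$, and the second equation of~\eqref{profile}, now read
\[
\alpha_i+\beta_i=1+O(\ell^{-1}),\qquad\tfrac32\beta_i+\sum_{j\ne i}\beta_j=\tfrac32\theta+O(\ell^{-1}).
\]
The remainders are continuous in $(\alpha,\beta)$.
The linear part is invertible, with solution $\alpha_i=1-\phi$ and $\beta_i=\phi$.
Brouwer's theorem gives an exact solution within $O(\ell^{-1})$ of it.

We put the maximum of $u_i$ at $0$ and define $z_i$ by $u_i(z_i)=\frac12$.
Then $u_i(z_i+\cdot)\to\psi$ locally uniformly, by continuous dependence on the data.
Monotonicity gives~\eqref{mesa}.
\end{proof}

\subsection{Perturbations which travel with the pattern}

The space $\cZ$ is invariant under $\cM$.
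The eigenvalue problem in $\cZ$ is
\begin{equation}
\label{nlep}
(2\lambda-L_i)v_i=\lambda m_i-\zeta_iu_i,
\end{equation}
where
\[
L_i=\partial_x^2+F'(u_i)+w_i,\qquad m_i=\av{v_i},\qquad y_i=\av{u_iv_i},\qquad\zeta_i=\tfrac32m_i+2\sum_{j\ne i}y_j.
\]
The operator $L_i$ has a positive eigenvalue, which corresponds to a change in the width of the band.
We will see that the conservation of mass removes this instability.

\begin{lemma}
\label{lem-L}
For $\ell$ large, $L_i$ has exactly one eigenvalue $\mu_i\ge-\frac14$ on even periodic functions, and $\mu_i=O(e^{-c\ell})$.
If its eigenfunction $\chi_i>0$ is normalized by $\int\chi_i=1$, then
\[
\int u_i\chi_i\to\tfrac12,\qquad\int\chi_i^2\to\kappa:=\tfrac12\int_\R(\psi')^2,
\]
where the integrals on the left are taken over one period.
\end{lemma}

\begin{proof}
We work on $(0,\ell_i/2)$ with Neumann conditions.
Since $F'(0)=F'(1)=-\frac12$, the potential is less than $-\frac25$ outside a fixed neighborhood of $z_i$.
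By the maximum principle, an $L^2$-normalized eigenfunction with eigenvalue at least $-\frac14$ is bounded by $Ce^{-c|x-z_i|}$.
After a shift by $z_i$, it therefore converges along subsequences, in $L^1\cap L^2$, to an eigenfunction on $\R$ of
\[
\partial_x^2+F'(\psi)=\partial_x^2-\tfrac12+\tfrac34\cosh^{-2}\!\big(\tfrac x{2\sqrt2}\big).
\]
This P\"oschl--Teller operator has the simple eigenvalues $0$ and $-\frac38$ and no others, and its kernel is spanned by $\psi'$.
By orthogonality, $L_i$ has at most one eigenvalue in $[-\frac14,\infty)$.
It has one, because $u_i'$ is a Dirichlet eigenfunction with eigenvalue $0$, so that the top Neumann eigenvalue is positive.
Thus $\chi_i(z_i+\cdot)\to\frac12|\psi'|$, which gives the two limits.
Finally, Green's formula gives
\[
\mu_i\int_0^{\ell_i/2}\chi_iu_i'=-\big[\chi_iu_i''\big]_0^{\ell_i/2}=O(e^{-c\ell}),
\]
and the integral on the left has a nonzero limit.
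\end{proof}

\begin{proposition}
\label{prop-Z}
For $\ell$ large, the nonzero eigenvalues of $\cM$ in $\cZ$ have negative real part, and its generalized kernel in $\cZ$ is spanned by the $\partial_iV$, $i\le p$.
\end{proposition}

\begin{proof}
The problem splits into odd and even $v_i$.
For odd functions it is the self-adjoint problem $L_iv_i=2\lambda v_i$.
There $u_i'$ is the ground state, since it does not vanish on $(0,\ell_i/2)$.
This gives the kernel, and all other odd eigenvalues are negative.

Suppose that, along a sequence $\ell\to\infty$, there is an even eigenvector with $\re\lambda\ge0$.
The operator $\cD$ is nonpositive and $\cM-\cD$ is bounded in $L^2$ uniformly in $\ell$, so $\lambda$ is bounded.
Write $v_i=\ell_it_i\chi_i+v_i^\perp$ with $v_i^\perp$ orthogonal to $\chi_i$.
The component of~\eqref{nlep} along $\chi_i$ is
\begin{equation}
\label{interface}
(2\lambda-\mu_i)\,\ell_i\,t_i\int\chi_i^2=\lambda m_i-\zeta_i\int u_i\chi_i.
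\end{equation}

We measure $v_i^\perp$ in the averaged norm $\av{|\cdot|^2}^{1/2}$.
In this norm, $(L_i+\frac12)1$ and $(L_i+\frac12)u_i$ are $o(1)$ by~\eqref{mesa}, and the projections of $1$ and $u_i$ on $\chi_i$ are $O(\ell^{-1/2})$.
On even functions orthogonal to $\chi_i$, the operator $(2\lambda-L_i)^{-1}$ has norm at most $4$. Hence
\[
v_i^\perp=\frac{\lambda m_i-\zeta_iu_i}{2\lambda+\frac12}+o(|m_i|+|\zeta_i|).
\]
In particular $(t,m,y)\ne0$, and we normalize this vector to have length $1$.
Along a subsequence, $\lambda$, $\phi$, $t$, $m$ and $y$ converge.
Since $\av{u_i}$ and $\av{u_i^2}$ tend to $\phi$, the limits satisfy
\begin{equation}
\label{bulk}
m_i=t_i+\frac{\lambda m_i-\phi\zeta_i}{2\lambda+\frac12},\qquad y_i=\frac{t_i}2+\phi\,\frac{\lambda m_i-\zeta_i}{2\lambda+\frac12}.
\end{equation}
After a further extraction we are in one of two cases.

\emph{Case 1: $\ell|\lambda|\to\infty$.}
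Then $t=0$ in the limit, by~\eqref{interface}. Equations~\eqref{bulk} give
\[
(\lambda+\tfrac12)m_i=-\phi\zeta_i,\qquad y_i=\frac{(1+\phi)\lambda+\frac12}{2\lambda+\frac12}\,m_i.
\]
So $|y_i|\le|m_i|$ and $m\ne0$.
For the index $i$ which maximizes $|m_i|$, the first equation gives $|\lambda+\frac12+\frac32\phi|\le2\phi$.
This is impossible for $\re\lambda\ge0$ and $\phi<1$.

\emph{Case 2: $\ell\lambda\to\lambda_*$, with $\re\lambda_*\ge0$.}
Now~\eqref{bulk} reads $m=t-2\phi\zeta$ and $y=\frac12t-2\phi\zeta$.
Inserting this in the definition of $\zeta$ gives $\zeta=Mt$ for a real symmetric matrix $M$.
If $p=1$, then $M=\frac3{2(1+3\phi)}$.
If $p=2$, the eigenvectors of $M$ are $(1,1)$ and $(1,-1)$, with eigenvalues $\frac5{2(1+7\phi)}$ and $\frac1{2(1-\phi)}$.
So $M$ is positive definite, and $t\ne0$ by the normalization.
The limit of~\eqref{interface} is $4\kappa\lambda_*a_it_i=-(Mt)_i$.
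Multiplying by $\bar t_i$ and summing gives $\lambda_*<0$, a contradiction.
\end{proof}

\subsection{Oblique perturbations of a band}

The remaining spectrum is computed mode by mode.
Let $r=\frac32q-|u|^2$.
By~\eqref{def-cN}, the matrix element of $\cN'(V)$ from a mode $(q^{\rm in},v^{\rm in})e^{ik\cdot x}$ to a mode $(q^{\rm out},v^{\rm out})e^{ik'\cdot x}$ is the Fourier coefficient at $k'-k$ of
\begin{equation}
\label{element}
r\,v^{\rm in}\cdot v^{\rm out}+(u\cdot v^{\rm out})\big(\tfrac32q^{\rm in}-2\,u\cdot v^{\rm in}\big).
\end{equation}
It is kept in $\cM$ only if the two modes have the same frequency.
The diagonal entries of $\cM$ are
\begin{equation}
\label{diagonal}
\tfrac12\big(\Gamma(e)-|k|^2\big)\quad\text{(acoustic)},\qquad\av{r-2(u\cdot e')^2}-d'|k|^2\quad\text{(shear)},
\end{equation}
where
\begin{equation}
\label{def-Gamma}
\Gamma(e)=\av{r+\tfrac32u\cdot e-2(u\cdot e)^2}.
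\end{equation}
For the patterns of Lemma~\ref{lem-profile},
\[
\av r=\tfrac32\theta-\tfrac12-p\,\phi+o(1)=-\tfrac12(1-\phi)+o(1).
\]
So the diagonal entries of all shear modes are negative.

\begin{proposition}
\label{prop-band}
Let $p=1$ and let $\ell$ be large.
For $0<\theta<1$, the pattern is spectrally stable among functions of $x_1$.
It is spectrally stable for $0<\theta<\frac{16}{25}$, and $\cM$ has a positive eigenvalue for $\frac{16}{25}<\theta<1$.
\end{proposition}

\begin{proof}
Here $\phi=\theta$.
The operator $\cM$ preserves the frequency and the transverse wave vector $k_\perp=(k_2,\dots,k_n)$.
Write $\alpha=e\cdot e_1$ for an acoustic mode. Then $\Gamma(e)=-P(\alpha)+o(1)$, uniformly in $e$, where
\[
P(\alpha)=\tfrac12(1-\theta)-\theta(\tfrac32\alpha-2\alpha^2)=\tfrac12-\tfrac{25}{32}\theta+2\theta(\alpha-\tfrac38)^2.
\]

\emph{Modes with $k_\perp=0$.}
By~\eqref{element}, a shear mode with $e'\perp e_1$ is coupled to no other mode.
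The other modes outside $\cZ$ are acoustic with $e=-e_1$.
Their frequencies $-2k_1$ are distinct and nonzero, so they are also uncoupled, and $P(-1)>0$.
With Proposition~\ref{prop-Z}, this proves the first assertion.

\emph{Modes with $k_\perp\ne0$.}
A shear mode polarized orthogonally to $e_1$ and $k_\perp$ is again uncoupled.
Consider the modes polarized in the plane of $e_1$ and $k_\perp$.
The functions $k_1\mapsto|k|-k_1$ and $k_1\mapsto-|k|-k_1$ are injective and have opposite signs.
So each frequency carries at most one acoustic mode and one shear mode, and $\cM$ splits into blocks of size $1$ or $2$.
For $\theta<\frac{16}{25}$ we have $P>0$, and the blocks of size $1$ are negative.

A block of size $2$ occurs when $|k|\in\frac{2\pi}{\ell_1}\mathbb Z$.
The acoustic mode $(k,e)$ then has the same frequency as the shear mode with
\[
k'=(k\cdot e)(e-e_1),\qquad e'=\frac{e+e_1}{|e+e_1|},\qquad e'\cdot e=e'\cdot e_1=\sqrt{\tfrac{1+\alpha}2}.
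\]
Let $\mathbf 1_\theta$ be the indicator function of $|x_1|<\theta\ell_1/2$.
In the averaged $L^1$ norm, $u_1$ and $u_1^2$ are $\mathbf 1_\theta+o(1)$, and $r=\frac12\mathbf 1_\theta-\frac12+o(1)$.
Let $\beta$ be the Fourier coefficient of $\mathbf 1_\theta$ at $k'-k\ne0$, so that $|\beta|\le1/\pi$.
By~\eqref{element} and evenness, the block is the sum of the nonpositive diagonal matrix given by $\cD$ and of a real matrix
\[
\frac12\begin{pmatrix}-P(\alpha)&\beta\sqrt{1+\alpha}\,(\frac12-2\alpha)\\[2pt]\beta\sqrt{1+\alpha}\,(2-2\alpha)&-2Q(\alpha)\end{pmatrix}+o(1),\qquad Q(\alpha)=\tfrac12+\theta(\tfrac12+\alpha).
\]
The remainder is uniform in $k$.
For $\theta<\frac{16}{25}$ both diagonal entries are negative, so adding $\cD$ decreases the trace and increases the determinant.
It is thus enough to prove that, for $-1\le\alpha\le1$,
\begin{equation}
\label{determinant}
P(\alpha)Q(\alpha)>\pi^{-2}R(\alpha),\qquad R(\alpha)=(1-\alpha^2)(\tfrac12-2\alpha).
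\end{equation}
\begin{itemize}
\item[-] If $\alpha\ge\frac14$, then $R\le0$.
\item[-] If $|\alpha|\le\frac14$, then $P$ is nonincreasing in $\theta$, so $P\ge\frac{32}{25}(\alpha-\frac38)^2$. Also $Q\ge\frac12$ and $R\le\frac12-2\alpha\le4(\alpha-\frac38)^2$. We conclude because $\frac{16}{25}>\frac4{\pi^2}$.
\item[-] If $\alpha\le-\frac14$, then $R\le R(-\frac12)=\frac98$, so $\pi^{-2}R<\frac18$. For $\alpha\ge-\frac12$ we have $P,Q\ge\frac12$. For $\alpha\le-\frac12$ we have $P\ge\frac12(1+\theta)$ and $Q\ge\frac12(1-\theta)$, so $PQ\ge\frac14(1-\theta^2)>\frac18$.
\end{itemize}
This proves~\eqref{determinant} and spectral stability.

\emph{Instability.}
If $\theta>\frac{16}{25}$, then $P<0$ near $\alpha=\frac38$.
In the dual lattice of the box with $\ell=1$, choose a long vector $k^0$ with $k^0_1/|k^0|$ close to $\frac38$.
The lengths of $k^0$ and $k^0+\frac{2\pi}{a_1}e_1$ differ by an amount strictly between $0$ and $\frac{2\pi}{a_1}$.
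Replacing $k^0$ by the second vector if necessary, we have $|k^0|\notin\frac{2\pi}{a_1}\mathbb Z$.
The acoustic mode with $k=k^0/\ell$ and $e=k^0/|k^0|$ is then an eigenvector.
Its eigenvalue is $-\frac12P(\alpha)+o(1)>0$.
\end{proof}

\subsection{The cross sea}

\begin{proposition}
\label{prop-cross}
Let $n=p=2$ and let $a_1/a_2$ be transcendental.
For $0<\phi<\frac78$ and $\ell$ large, the pattern is spectrally stable.
\end{proposition}

\begin{proof}
We first list the coincidences of frequencies.
Let $\beta=a_1/a_2$.
Wave vectors have the form $\frac{2\pi}{\ell_1}(j_1,\beta j_2)$ with $j\in\mathbb Z^2$.
Up to the factor $\frac{2\pi}{\ell_1}$, frequencies have the form $\varrho-l$, where $l=j_1+\beta j_2$, and $\varrho^2=j_1^2+\beta^2j_2^2$ for acoustic modes while $\varrho=0$ for shear modes.

For an acoustic mode with $j_1j_2\ne0$ we have $\varrho\notin\mathbb Q(\beta)$, because the polynomial $j_1^2+j_2^2X^2$ has simple roots.
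Suppose that $\varrho-l=\varrho'-l'$.
Squaring $\varrho'=\varrho+l'-l$ shows that $\varrho(l'-l)\in\mathbb Q(\beta)$.
So $l=l'$, and the two modes are the same.
These modes are therefore uncoupled.
With $y=\phi\,e\cdot(e_1+e_2)$, formula~\eqref{def-Gamma} gives
\[
\Gamma(e)=-\tfrac12(1-\phi)+\tfrac32y-2y^2-2\phi(1-\phi)+o(1)\le2(\phi-\tfrac78)(\phi+\tfrac18)+o(1),
\]
since $\frac32y-2y^2\le\frac9{32}$. So their eigenvalues are negative.

The shear modes with $k\neq0$ have distinct nonzero frequencies.
The remaining modes outside $\cZ$ are acoustic with $e=-e_i$.
Such a mode, with wave vector $k$, shares its frequency only with the shear mode of wave vector $2k$.
Take $i=1$, so that $e'=e_2$; the case $i=2$ is the same.
By~\eqref{element}, both off-diagonal entries of the block have modulus
\[
\sqrt2\,\av{u_2}\,\big|\av{u_1e^{ik\cdot x}}\big|\le\big(2\av{u_1^2}\av{u_2^2}\big)^{1/2}.
\]
By~\eqref{diagonal}, the diagonal entries are strictly less than $-\av{u_1^2}$ and $-2\av{u_2^2}$.
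So the block has negative trace and positive determinant.
All other shear modes are eigenvectors with negative eigenvalues.
Proposition~\ref{prop-Z} completes the proof.
\end{proof}

\subsection{Phase transition and hysteresis}

\begin{proof}[Proof of Theorems~\ref{thm-band} and~\ref{thm-cross}]
Fix $I$ and $\delta$, and take $\ell$ large.
For each $\theta\in I$, Lemma~\ref{lem-profile} gives a pattern.
By~\eqref{mesa}, it is within $\delta/2$ of the profile displayed in the corresponding theorem.

For a band with $\theta<\frac{16}{25}$ we apply Propositions~\ref{prop-band} and~\ref{prop-persist}.
For a cross sea we apply Propositions~\ref{prop-cross} and~\ref{prop-persist}, noting that $\phi<\frac78$ means $\theta<\frac{35}{24}$.
For any $\theta\in(0,1)$, Proposition~\ref{prop-band} and Remark~\ref{rem-planar} give the existence of the band.
For $\theta>\frac{16}{25}$ it is unstable by Proposition~\ref{prop-unstable}.
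Each conclusion holds for $\eps$ small and for all densities in a neighborhood of $\theta$.
Finitely many such neighborhoods cover $I$.

It remains to prove Theorem~\ref{thm-band}(iii).
Let $\bar q=\theta-\frac13$.
The constants $(\bar q,0)$, and $(\bar q,u)$ with $|u|^2=\frac32\bar q$, are patterns with $\bc=0$.
The first one is the uniform state.
By~\eqref{branch} and~\eqref{scaling}, the others are the limits of the flocks as $\eps\to0$.
In both cases $\cN'(V)$ preserves $k$, so every acoustic mode is an eigenvector of $\cM$.

For the uniform state, the eigenvalues are $\frac34\bar q-\frac12|k|^2$ for $k\neq0$ and $\frac32\bar q-d'|k|^2$ for all~$k$.
If $\bar q<0$, Proposition~\ref{prop-persist} gives a stable wave.
This wave attracts the uniform state, so it is the uniform state.
If $\bar q>0$, Proposition~\ref{prop-unstable} applies with $k=0$.

For a flock we have $r=0$, and $\Gamma(e)=\frac32u\cdot e-2(u\cdot e)^2$ is positive for $0<u\cdot e<\frac34$.
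The directions of the dual lattice are dense.
By compactness, there is a finite set of lattice vectors $k^0$ for $\ell=1$ such that, for all $\theta\in I$ and all orientations of $u$, one of them satisfies $\Gamma(k^0/|k^0|)\ge c>0$.
For $\ell$ large, the mode with $k=k^0/\ell$ has a positive eigenvalue.
We conclude by Proposition~\ref{prop-unstable} and compactness.
\end{proof}

\section{Domain walls}
\label{sec-walls}

In this section we prove Theorem~\ref{thm-walls}.
All functions depend only on $x=x_1\in\R$ and on $\omega_1$, and $u$ is a scalar.
We treat the sign $+$; for the sign $-$, one replaces $\psi(x)$ by $\psi(-x)$ throughout.
We prescribe the speed $\Lambda+\sigma=\Lambda c$ and solve for the density of the gas.

\subsection{Elimination of the density}

The conservation of mass is satisfied if $q=q_0+u/c$ for a constant $q_0$.
The remaining equations for $Z=H-q=\sqrt n\,\omega_1u+Z_\perp$ are
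\begin{equation}
\label{wall}
\cT_\eps(D)Z=\Pi_1Z+N_\eps(q_0+u/c+Z),
\end{equation}
where $\cT_\eps(D)$ is the Fourier multiplier with symbol
\[
\cT_\eps(k)=\Pi_1-\frac{\cL-(n-1)(1-\hat K(\eta ke_1))\Pi_1}{d\eta^2}+ik\Lambda\big[\sqrt n\,(1-\Pi_0)\,\omega_1-c+c^{-1}\Pi_1\big].
\]
Let $\mathcal H^\pm$ be the axisymmetric elements of $H^{\pm1}(\Sp)$ with zero average.
For a Hilbert space $E$, let $\cX^m(E)$ be the space of functions $\psi Z_\infty+\widetilde Z$ with $Z_\infty\in E$ and $\widetilde Z\in H^m(\R;E)$, with the product norm.
We take $m=n+1$.

\begin{lemma}
\label{lem-wall}
As $\eps\to0$, uniformly for bounded $\sigma$,
\[
\cT_\eps(D)^{-1}\to(1-\partial_x^2-2\sigma\partial_x)^{-1}\Pi_1
\]
in the norm of operators from $\cX^m(\mathcal H^-)$ to $\cX^m(\mathcal H^+)$.
\end{lemma}

\begin{proof}
Let $\|Z\|_\eta^2=|u|^2+\eta^{-2}\|Z_\perp\|^2_{H^1(\Sp)}$.
The bracket in $\cT_\eps(k)$ is symmetric, so $\cT_\eps(k)$ is coercive for $\|\cdot\|_\eta$, uniformly in $k$ and $\eps$.
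Hence $\cT_\eps(k)^{-1}:\mathcal H^-\to\mathcal H^+$ is uniformly bounded, and it differs from $\Pi_1\cT_\eps(k)^{-1}\Pi_1$ by $O(\eta)$.
The latter is the reciprocal of the Schur complement
\[
1+\frac{(n-1)(1-\hat K(\eta ke_1))}{d\eta^2}-ik\Lambda(c-c^{-1})+\frac{k^2}d\big(\mathcal R(\eta k)\varphi,\varphi\big).
\]
Here $\varphi=\Pi_2(\sqrt n\,\omega_1^2)$, and $\mathcal R(\xi)$ is the inverse of $-\Delta_\omega+i\xi(1-\Pi)(\omega_1-c/\sqrt n)$ on the range of $1-\Pi$.
We have $(\mathcal R(0)\varphi,\varphi)=\frac{n-1}{n^2(n+2)}$ and $\Lambda(c-c^{-1})\to2\sigma$.
So the Schur complement tends to $1+k^2-2i\sigma k$, locally uniformly in $k$.
Moreover
\[
\re(\mathcal R(\xi)\varphi,\varphi)=\|\nabla_\omega\mathcal R(\xi)\varphi\|^2\ge C^{-1}(1+\xi^2)^{-1}.
\]
The real part of the Schur complement is thus at least $C^{-1}\min(k^2,\eta^{-2})$.
It follows that the symbols $\cT_\eps(k)^{-1}$ converge uniformly on $\R$, which proves the lemma on $H^m(\R;\mathcal H^-)$.

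It remains to treat $\psi Z_\infty$.
A multiplier $M(D)$ maps it to $\psi M(0)Z_\infty$, plus the function with Fourier transform
\[
\frac{M(k)-M(0)}{ik}\,\widehat{\psi'}(k)\,Z_\infty.
\]
For $|k|\le1$, the form of $\cT_\eps(k)-\cT_\eps(0)$ is bounded by $C|k|\,\|Z\|_\eta\|Z'\|_\eta$.
By the resolvent identity, $\cT_\eps(k)^{-1}-\cT_\eps(0)^{-1}=O(|k|)$ uniformly in $\eps$.
Since $\psi'$ is a Schwartz function, dominated convergence ends the proof.
\end{proof}

\subsection{Existence and speed of the walls}

\begin{proof}[Proof of Theorem~\ref{thm-walls}]
Let $\sigma=\frac3{2\sqrt2}(y-1)$.
We apply $\cT_\eps(D)^{-1}$ to~\eqref{wall} and write the result as $Z=\mathcal G_\eps(Z,q_0)$.
We add the condition $u(0)=y/2$.

The space $\cX^m(\R)$ is an algebra, stable under smooth functions which vanish at $0$.
So the right-hand side of~\eqref{wall} is a smooth map from $\cX^m(\mathcal H^+)\times\R$ to $\cX^m(\mathcal H^-)$, with bounds uniform in $\eps$.
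We have $\|K_\eta*u-u\|_{H^{m-1}}\le C\eta\|u\|_{\cX^m}$, and the limit operator of Lemma~\ref{lem-wall} gains two derivatives.
Hence $\mathcal G_\eps$ converges in $C^1$ on bounded sets to a map $\mathcal G_0$.
The fixed points of $\mathcal G_0$ are given by $Z_\perp=0$ and
\begin{equation}
\label{nagumo}
u''+2\sigma u'+(\tfrac32q_0+\tfrac32u-u^2)\,u=0.
\end{equation}
For $q_0=\frac23y^2-y<0$, the nonlinearity is $u(y-u)(u-\frac32+y)$.
The function $u=y\psi(yx)$ satisfies $u'=-\frac1{\sqrt2}u(y-u)$, and substitution shows that it solves~\eqref{nagumo}.

We check that this solution is nondegenerate.
The linearization is triangular, and is the identity on $Z_\perp$.
Let $L$ be the linearization of~\eqref{nagumo} with respect to $u$.
Its potential has negative limits at both ends, because $\frac34<y<\frac32$.
So $L:\cX^m\to\cX^{m-2}$ is Fredholm of index $0$.
Its kernel is spanned by $u'$.
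Its range is the annihilator of $e^{2\sigma x}u'$, which decays exponentially since $2|\sigma|<y/\sqrt2$.
The derivative of~\eqref{nagumo} with respect to $q_0$ is $\frac32u$, and we have
\[
\int_\R e^{2\sigma x}u\,u'\,\dd x\ne0,\qquad u'(0)\ne0.
\]
So the full linearization, with unknowns $(Z,q_0)$, is invertible.

The contraction principle now gives a solution of~\eqref{wall} for $\eps$ small, which converges to the explicit one uniformly in $y$.
It depends continuously on $y$, because the contraction is uniform and $\mathcal G_\eps(Z,q_0)$ is continuous in $\sigma$.
At one end the wave tends to the constant $q_0<0$.
At the other end it tends to a homogeneous equilibrium whose current is nonzero and of order $\eps$, that is, to a flock.

Let $q_0^\pm(y)$ be the value of $q_0$ for the wall $H^\pm_y$.
The function $q_0^+(y)-q_0^-(2-y)$ is continuous and converges uniformly near $y=1$ to $\frac23(y-1)$.
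So it vanishes at some $y_\eps\to1$.
The two corresponding walls have the same $\sigma$ and the same $q_0$.
Their limits $Z_\infty$ solve the same equation, namely~\eqref{wall} for constant $Z$.
This equation has only one solution near $\sqrt n\,\omega_1$, because $1$ is a simple root of $F$.
So the end states agree.
Their values of $q$ tend to $-\frac13$ and $\frac23$, which correspond to $\rho_{\rm gas}$ and $\rho_{\rm liq}$ by~\eqref{scaling}.
\end{proof}

\section{Conclusion}
\label{sec-conclusion}

For weak alignment, the second-order transition of the homogeneous kinetic model is replaced in large boxes by a liquid--gas transition.
Stable ordered states exist below the critical density, and they are bands.
A band loses stability to oblique waves when the liquid fraction exceeds $\frac{16}{25}$, while crossing bands remain stable in the plane at higher densities.

Several questions remain open.
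We do not know the global dynamics of the averaged system, and in particular which pattern is selected when the uniform state loses its stability.
We have not studied the stability of the walls in the whole space, nor boxes of unbounded size at fixed $\eps$.
The linear law $\nu(|J|)=|J|$ with constant noise has $b=0$ and is not covered.

\appendix
\section{Appendix: proof of Lemma~\ref{lem-linear}}
\label{sec-linear}

We use the norm and scalar product of $L^2(\Sp)$.
Since $\hat K$ is real and $|\hat K|\le1$, the dissipation $\mathcal E(h)=-\re(B(\xi)h,h)$ satisfies
\[
\mathcal E(h)=\|\nabla_\omega h_\perp\|^2+(n-1)(1-\hat K(\xi))\|\Pi_1h\|^2\ge c\|h_\perp\|^2_{H^1(\Sp)}.
\]
So the semigroup is a contraction.
Summing over the Fourier modes gives
\[
\frac12\frac{\dd}{\dd t}\|h\|_s^2+\frac c{\eta^2}\|h_\perp\|_{Y^+}^2\le\|\Pi G\|_s\|h\|_s+\|G_\perp\|_{Y^-}\|h_\perp\|_{Y^+},
\]
and (ii) follows from Young's inequality.
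For (i) we will use the identity
\begin{equation}
\label{second-moment}
\big\|\Pi_2\big[(\omega\cdot k)\sqrt n\,\omega\cdot u\big]\big\|^2=\frac{n|k|^2|u|^2+(n-2)|k\cdot u|^2}{n(n+2)},
\end{equation}
which follows from the fourth moments of the sphere.

\emph{High frequencies.}
Write $\xi=|\xi|e$, $T_1=\Pi_1(\omega\cdot e)\Pi_0$ and $T_2=\Pi_2(\omega\cdot e)\Pi_1$.
Consider the skew-adjoint operator $R=\beta(T_1-T_1^*)+T_2-T_2^*$. If $h=\Pi h$, then
\[
\re((\omega\cdot e)h,Rh)=\beta\|T_1h\|^2-\beta\|T_1^*h\|^2+\|T_2h\|^2.
\]
By~\eqref{second-moment}, this is at least $c\|h\|^2$ for a small fixed $\beta>0$.
For general $h$, the left-hand side is therefore at least $c\|h\|^2-C\|h_\perp\|^2$.
Since $R\cL$ is bounded, the solutions of $\partial_th=B(\xi)h$ satisfy
\[
\frac{\dd}{\dd t}(h,iRh)\le-c|\xi|\,\|h\|^2+C|\xi|\,\mathcal E(h)+C\sqrt{\mathcal E(h)}\,\|h\|.
\]
For small $\delta>0$, the functional $\|h\|^2+\delta\frac{|\xi|}{1+|\xi|^2}(h,iRh)$ is equivalent to $\|h\|^2$, and by Young's inequality it decays at the rate $c\min(1,|\xi|^2)$.
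On the Fourier mode $k$ we obtain
\[
\|e^{t\mathcal A_\eps}\|\le Ce^{-ct\min(|k|^2,\eta^{-2})}.
\]
So it is enough to prove (i) for each fixed $k$.

\emph{A fixed mode, outside the range of $\Pi$.}
The energy estimate for $h_\perp$ gives
\[
\|(1-\Pi)e^{t\mathcal A_\eps}\|\le e^{-2nt/(d\eta^2)}+\eta|k|.
\]
The adjoint semigroup is obtained by changing $k$ into $-k$.
Hence $e^{t\mathcal A_\eps}(1-\Pi)\to0$ in norm for $t>0$.

\emph{A fixed mode, in the range of $\Pi$.}
The case $k=0$ is immediate.
For $k\ne0$, the operator $\Pi(\omega\cdot k)\Pi$ maps $(q,u)$ to $(k\cdot u,qk)/\sqrt n$.
Its eigenvectors $\varphi$ are the acoustic and shear vectors, with eigenvalues $\mu=k\cdot e/\sqrt n$ and $\mu=0$.
We look for $\varphi_\eta=\varphi+\eta\varphi_1+\eta^2\varphi_2$ such that
\begin{equation}
\label{quasimode}
B(\eta k)\varphi_\eta=(-i\eta\mu-\eta^2\kappa)\varphi_\eta+o(\eta^2).
\end{equation}
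At order $\eta$ we find $\varphi_1=-\frac i{2n}\Pi_2(\omega\cdot k)\varphi+\varphi'$, where $\varphi'=\Pi\varphi'$ is free.
At order $\eta^2$, the equation for $\varphi_2$ can be solved if
\[
(G-\kappa)\varphi+i\big(\Pi(\omega\cdot k)-\mu\big)\varphi'=0,\qquad G=\tfrac1{2n}\Pi(\omega\cdot k)\Pi_2(\omega\cdot k)\Pi+(n-1)K_2|k|^2\Pi_1.
\]
A suitable $\varphi'$ exists if the compression of $G$ to the eigenspace of $\mu$ is $\kappa$ times the identity.
By~\eqref{second-moment} this holds, with $\kappa=\frac12d|k|^2$ for acoustic vectors and $\kappa=dd'|k|^2$ for shear vectors.
Since the semigroup is a contraction, \eqref{quasimode} and the Duhamel formula give
\[
e^{t\mathcal A_\eps}\varphi=e^{-i\mu t/(d\eta)}e^{-\kappa t/d}\varphi+o(1)=U(\Lambda t)e^{t\cD}\varphi+o(1),
\]
uniformly for bounded $t\ge0$. This ends the proof.\qed

\end{document}
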